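\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[parfill]{parskip}
\usepackage[most]{tcolorbox}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ball}{Ball}
\DeclareMathOperator{\poly}{poly}
\newcommand{\R}{\mathbb{R}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\eps}{\varepsilon}

\title{Constant-Stretch Spanners in High-Dimensional $\ell_\infty$\\ in Almost-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how quickly a sparse spanner can be built for $n$ points in $\ell_\infty^d$. Constant stretch with $n^{1+\eps}$ edges is easy to achieve once all pairwise distances are known, but computing them directly takes $n^2d$ time. The published algorithms that avoid quadratic time have stretch growing with the dimension. The best of them have the factor $\log\log d$ that goes back to Indyk's nearest neighbor data structure (FOCS 1998).

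We remove this factor. For every $\eps>0$ and polynomially bounded aspect ratio, we build a $2$-hop spanner with stretch $O_\eps(1)$ and $O(n^{1+\eps})$ edges in time $O(n^{1+\eps}d+n^{5/3+\eps})$. For $d\ge n^{2/3}$, this is within a factor $n^\eps$ of the size of the input. In the same time we get constant-factor approximations for all nearest neighbors and the minimum spanning tree, and a constant-distortion embedding into $O(n^\eps)$ dimensions of $\ell_\infty$.

Our main tool is a \emph{filter}: a low-rank matrix that equals $1$ on every close pair of points and is small on most far pairs. We show that filters of small factorization norm can be learned from a sample of far pairs, without knowing any close pair.
\end{abstract}

\section{Introduction}
A \emph{spanner} of stretch $c$ for a set $X$ of $n$ points in a metric space is a graph on $X$, with each edge weighted by the distance between its endpoints, in which every pair $x,y$ is joined by a path of length at most $c\cdot\dist(x,y)$. It is a \emph{$2$-hop} spanner if these paths have at most two edges. Every metric has a spanner with stretch $2k-1$ and $O(n^{1+1/k})$ edges \cite{ADDJS}. A sparse spanner turns most proximity problems on $X$ into problems on a sparse graph, so the time needed to construct it is the main concern.

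If distances are given by a black box, a quadratic number of them must be examined, since one close pair can hide anywhere. Geometry can help. In Euclidean space, dimension reduction and hashing give constant stretch in time $n^{1+\eps}d$ \cite{HIS}. Andoni, Paez, Singal and Zhang \cite{APSZ} ask which other metrics admit subquadratic constructions, and show that the question is equivalent to batch approximate nearest neighbor search.

\paragraph{The $\log\log d$ Factor in $\ell_\infty$}
We consider $\ell_\infty^d$, which contains every $n$-point metric once $d\ge n$. Fast algorithms for this space rest on the separators of Indyk \cite{Ind}, which give approximation $O(\eps^{-1}\log\log d)$ for nearest neighbor search. Krauthgamer, Petruschka and Petruschka \cite{KPP} recently used them to build sparse covers with the same factor in time $\tilde O(n^{1+\eps}d^2)$, and derived spanners from these covers. For decision trees the factor $\log\log d$ is necessary \cite{ACP}, so a constant factor calls for a different kind of algorithm.

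\paragraph{Polynomial Dimension}
When $d=n^{\Omega(1)}$, even a running time of $n^{1+\eps}\poly(d)$ may be no better than brute force. One would like to reduce the dimension first. Matou\v{s}ek \cite{Mat} showed that $n^\eps$ dimensions suffice for constant distortion. However, his coordinates are distances to large random subsets of $X$, and computing them is itself a nearest neighbor problem. Methods that treat all pairs by matrix multiplication \cite{ILLP,GS} need at least $n^\omega$ time when $d=n$, while the input has size $n^2$.

\subsection{Main Results}
Our main result achieves constant stretch with a running time that is linear in $d$ and far below quadratic in $n$.

\begin{theorem}\label{thm:main}
For every $\eps\in(0,1)$, there is a randomized algorithm that, given $n$ points in $\ell_\infty^d$ with all pairwise distances in $[1,\Delta]$, $\Delta\ge2$, constructs with high probability a $2$-hop spanner with
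\begin{itemize}
\item Stretch $2^{O(\eps^{-4}\log(2/\eps))}$, independent of $n$, $d$ and $\Delta$;
\item Size $O(n^{1+\eps}\log\Delta)$; and
\item Construction time $O\big((n^{1+\eps}d+n^{5/3+\eps})\log\Delta\big)$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm:apps}
Within the time bound of Theorem \ref{thm:main}, for some $c=2^{\poly(1/\eps)}$, one can compute with high probability
\begin{itemize}
\item For any partition $X=A\cup B$, a $c$-approximate nearest neighbor in $B$ of every point of $A$, and hence a $c$-approximate bichromatic closest pair;
\item A $c$-approximate minimum spanning tree; and
\item An embedding of $X$ into $\ell_\infty^{O(n^\eps)}$ with distortion $c$.
\end{itemize}
\end{theorem}

For example, take $d=n$ and $\Delta=\poly(n)$. Then the embedding approximates all pairwise distances within a constant factor in total time $n^{2+O(\eps)}$. For $d\le n^{2/3}$ our running time is $n^{5/3+\eps}$, and we do not know whether it can be made almost linear there. We have not optimized the constant $c$. Our algorithms are offline, and they do not give a data structure for queries that arrive one at a time.

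\subsection{Technical Overview}
Fix a distance scale, say $1$. The central task is to list the \emph{close} pairs, those at distance at most $1$, when the dimension is $n^{\text{small}}$ and few pairs are within a large constant distance. The remaining pairs are \emph{far}.

A coordinate and a threshold define a \emph{cut}, which consists of the pairs that lie on opposite sides of a slab of width $1$. No close pair lies in a cut. So if we subtract matrices supported on cuts from the all-ones matrix, the result still equals $1$ on all close pairs, wherever they are. We want to choose these matrices so that the result nearly vanishes on most far pairs and has a factorization into short vectors. This would be impossible if ``far'' meant only ``not close''.

The gap enters through a simple fact. If two points differ by more than $k+1$ in some coordinate, then every $k$-step walk between them crosses a cut of that coordinate. We apply this to the walks counted by the $k$-th power of a matrix. It shows that a matrix supported on far pairs cannot have large total sum unless its restriction to some cut has a large eigenvalue (Lemma \ref{lem:cut}). The loss is $n^{O(1/k)}$, as in the Moore bound, times a power of the dimension.

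This inequality is the dual form of the statement that good filters exist. A matrix multiplicative weights procedure turns it into an algorithm (Lemma \ref{lem:fit}). We train a constant number of filters on a sample of about $n^{5/3}$ pairs, each one on the weight left by the earlier ones, and multiply them entrywise. The product has total mass about $n^{4/3}$, so fast matrix multiplication can locate the entries equal to $1$.

To get linear dependence on $d$, we do not try to preserve all distances at once. We compute a few Lipschitz functions under which every ball is polynomially smaller than the whole set (Lemma \ref{lem:reduce}). Each costs $O(nd)$ time. We use the listing algorithm to cover this low-dimensional image by balls with small total size, and recurse inside each ball with the original coordinates. The recursion has constant depth.

\subsection{Related Work}
\paragraph{Proximity in $\ell_\infty$}
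Under the Orthogonal Vectors Hypothesis, approximating the closest pair within a factor below $2$ takes quadratic time \cite{DKL}, so some constant loss is expected. White and Zhang \cite{WZ} select $n^{1+1/k}$ coordinates that preserve all distances up to $O(k)$, after computing all distances. Their girth argument uses the fact about walks stated above, and Lemma \ref{lem:sep} is a spectral form of that argument. Lemma \ref{lem:one} is a variant of Indyk's median and tail argument \cite{Ind}, combined with region growing \cite{AP}.

\paragraph{Finding Correlated Pairs}
Valiant \cite{Val} introduced the method of summing groups of vectors and multiplying matrices to find correlated pairs. It was sharpened in \cite{KKK}. Our last listing step follows this method, with the index decoding of \cite{Pagh} and the random tensor features of \cite{KK}. The new part is the construction of the vectors.

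\paragraph{Other Tools}
Lemma \ref{lem:cut} uses the random partition of \cite{CKR}. Lemma \ref{lem:fit} is a Frank--Wolfe version of the matrix multiplicative weights method \cite{AK}. Its vectors resemble a dual solution to the quantum adversary bound \cite{LMRSS}. Learning a matrix of small factorization norm from sampled entries is studied in \cite{SS}. The levels in Lemma \ref{lem:cover} are those of Thorup and Zwick \cite{TZ}.

\section{Preliminaries}
We work on a real RAM with square roots. We fix an integer $t\ge3$, which will be $\Theta(1/\eps)$, and assume $n$ is large in terms of $t$. Constants in $O(\cdot)$ may depend on $t$, except in exponents, where they are absolute. \emph{With high probability} (w.h.p.) means with probability $1-n^{-a}$ for any desired constant $a$. Every subproblem that we do not solve by brute force has a size parameter $m$ with $n^{1/t}\le m\le n$, so $\log n=m^{o(1)}$.

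All distances are $\ell_\infty$ distances, and $\Ball(x,a)$ is the closed ball in the point set under discussion. For a vector, $|\cdot|$ is the Euclidean norm. For a matrix $T$, we write $\Sigma(T)$ for the sum of its entries, $T\circ Q$ for the entrywise product, and $\|T\|_p$ for the Schatten $p$-norm. So $\|T\|_2$ is the Frobenius norm. We use the following standard facts.
\begin{itemize}
\item (H\"older \cite{Bha}.) A product of $k-1$ copies of $T$ and any number of matrices of operator norm at most $1$, in any order, has Frobenius norm at most $\|T\|_{2k-2}^{k-1}$.
\item (Golden--Thompson \cite{Bha}.) For symmetric $H$ and $G$, $\tr e^{H+G}\le\tr(e^He^G)$.
\item (Johnson--Lindenstrauss \cite{Ach}.) Given $\poly(n)$ vectors, a scaled random sign matrix maps them to $O(\kappa^{-2}\log n)$ dimensions so that w.h.p.\ each inner product $\langle a,b\rangle$ changes by at most $\kappa|a||b|$.
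\item (\cite{CW}.) Two $h\times h$ matrices can be multiplied in $O(h^{2.4})$ operations.
\end{itemize}

\section{Filters}
In this section, $V$ is a multiset of $N\le 2n$ points in $[0,L]^D$, and $k$ is the odd integer in $\{t^2,t^2+1\}$. Put $c_0=2k(k+1)$. A pair is \emph{close} if its distance is at most $1$, and \emph{far} if its distance exceeds $c_0$.

\begin{definition}[Cut]
For a coordinate $i$ and an integer $\tau\in[0,L]$, the \emph{cut} $(i,\tau)$ has left side $\{x:x_i\le\tau\}$ and right side $\{x:x_i>\tau+1\}$. We identify it with the symmetric $0/1$ matrix $Q$ on $V$ that is $1$ on the pairs with one point on each side. The number of cuts is $q=D(\lfloor L\rfloor+1)$.
\end{definition}
Every cut is $0$ on every close pair.

\begin{definition}[Filter]
A \emph{filter} of dimension $r$ and width $\Gamma$ is a symmetric matrix $M(x,y)=\langle u(x),v(y)\rangle$, given by maps $u,v:V\to\R^r$ with $|u(x)|^2,|v(x)|^2\le\Gamma$, such that $M(x,y)=1$ for every close pair.
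\end{definition}

\subsection{An Inequality for Cuts}
We first treat matrices supported between two well-separated sets.

\begin{lemma}\label{lem:sep}
Let $U,W\subseteq V$, with all distances between $U$ and $W$ larger than $k+1$. Let $S$ be symmetric and supported on $(U\times W)\cup(W\times U)$. If $\|S\circ Q\|_\op\le1$ for every cut $Q$, then $\|S\|_\op\le k\sqrt{2q}\,N^{1/(2k)}$.
\end{lemma}
\begin{proof}
Fix a coordinate $i$, and let $\Pi_j$ be the diagonal projection onto $\{x:x_i\le j\}$. For an integer $\tau\ge0$, split each walk at the first step $j$ after which its $i$-th coordinate exceeds $\tau+j$. This gives
\[
(I-\Pi_{\tau+k})S^k\Pi_\tau=\sum_{j=1}^k(I-\Pi_{\tau+k})S^{k-j}\Big[(I-\Pi_{\tau+j})S\,\Pi_{\tau+j-1}\Big](S\Pi_{\tau+j-2})\cdots(S\Pi_\tau).
\]
The bracket is either zero or a block of $S\circ Q$ for the cut $(i,\tau+j-1)$, so its operator norm is at most $1$. Each term contains $k-1$ other copies of $S$. By H\"older's inequality, the left side has Frobenius norm at most $k\|S\|_{2k-2}^{k-1}$.

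Since $k$ is odd, $S^k$ is also supported on $(U\times W)\cup(W\times U)$. Each pair there can be named $x,y$ so that $y_i>x_i+k+1$ for some $i$. The entry $(y,x)$ then lies in the block above with $\tau=\lceil x_i\rceil\le L$. So the $q$ blocks and their transposes cover the support of $S^k$, and
\[
\|S\|_{2k}^k=\|S^k\|_2\le k\sqrt{2q}\,\|S\|_{2k-2}^{k-1}\le k\sqrt{2q}\,N^{1/(2k)}\|S\|_{2k}^{k-1}.
\]
The last step is the power mean inequality for the $N$ singular values. Finally, $\|S\|_\op\le\|S\|_{2k}$.
\end{proof}

We now allow any support on far pairs. Set
\[
\Lambda=4^{k+1}k\sqrt{2q}\,N^{7/k}.
\]

\begin{lemma}\label{lem:cut}
Let $T$ be symmetric and supported on far pairs. Let $Y$ be a nonnegative diagonal matrix with $T\circ Q\preceq Y$ for every cut $Q$. Then $\Sigma(T)\le\Lambda\tr Y$.
\end{lemma}
\begin{proof}
We may assume $\Sigma(T)>0$ and, by continuity, that $Y$ is invertible. Put $S=Y^{-1/2}TY^{-1/2}$. Each $S\circ Q$ is bipartite, so its spectrum is symmetric about $0$. Hence $S\circ Q\preceq I$ implies $\|S\circ Q\|_\op\le1$.

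Let $b=k+1$. Call a radius $a\in\{0,b,\dots,(k-1)b\}$ \emph{good} for $x$ if
\[
|\Ball(x,a)|\ge N^{-3/k}|\Ball(x,a+b)|.
\]
The product of the $k$ ratios $|\Ball(x,a)|/|\Ball(x,a+b)|$ is at least $1/N$, so fewer than $k/3$ radii are bad for $x$. Any two points therefore share a good radius. Group the points by their sets of good radii. There are two groups $V_1,V_2$, possibly equal, such that $T$ sums to at least $4^{-k}\Sigma(T)$ over $V_1\times V_2$. Fix a radius $a$ that is good for both.

Order $V$ at random, and color each point red or blue independently and uniformly. The \emph{leader} of $x$ is the first point of $\Ball(x,a+b)$. Let $U$ be the set of $x\in V_1$ whose leader is red and lies in $\Ball(x,a)$. Let $W$ be the set of $y\in V_2$ whose leader is blue and lies in $\Ball(y,a)$. Suppose $x\in U$ and $y\in W$ were within distance $b$. Then each leader would lie in the larger ball of the other point, so the leaders would coincide. Their colors differ, so all distances between $U$ and $W$ exceed $k+1$.

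A point $x$ of $V_1$ joins $U$, and a point $x$ of $V_2$ joins $W$, with probability
\[
\pi(x)=\frac{|\Ball(x,a)|}{2|\Ball(x,a+b)|}\ge\tfrac12N^{-3/k}.
\]
For a far pair $x,y$, the two balls of radius $a+b\le kb$ are disjoint, so the events $x\in U$ and $y\in W$ are independent. Taking expectations, some outcome satisfies
\[
4^{-k}\Sigma(T)\le\sum_{x\in U,\,y\in W}\frac{T(x,y)}{\pi(x)\pi(y)}=\sum_{x\in U,\,y\in W}\frac{\sqrt{Y_{xx}}}{\pi(x)}\,S(x,y)\,\frac{\sqrt{Y_{yy}}}{\pi(y)}\le4N^{6/k}\,\|S'\|_\op\tr Y,
\]
where $S'$ is the restriction of $S$ to $(U\times W)\cup(W\times U)$. The operator norm of $S'\circ Q$ equals that of the $U\times W$ block of $S\circ Q$, which is at most $1$. Lemma \ref{lem:sep} applied to $S'$ finishes the proof.
\end{proof}

\subsection{Filter Construction}
\begin{lemma}\label{lem:fit}
Let $w\ge0$ be a symmetric matrix supported on $Z$ far pairs, with $\Sigma(w)=1$, and let $\eta\in(0,1)$. W.h.p., one can compute a filter $M$ of width $\Lambda+2$ with
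\[
\sum_{x,y}w(x,y)\,|M(x,y)|\le\eta .
\]
Its dimension is a number $r=(q\Lambda\log n/\eta)^{O(1)}$ that does not depend on $w$, and the time is $(Z+N)\,r^{O(1)}$.
\end{lemma}

Let $\mu(x)=\sum_yw(x,y)$. Points with $\mu(x)=0$ are left out of the matrices below, and their vectors $z_Q(x)$ will be zero. Set
\[
\xi=\frac{\eta}{12},\qquad\theta=\frac1{Nq},\qquad\beta=\frac{\Lambda\ln(\Lambda/\theta)+1}{\xi},\qquad\alpha=\frac{\xi}{32\beta^2}.
\]
A \emph{state} consists of a symmetric matrix $\sigma$ on the support of $w$, with entries in $[-1,1]$, and a vector $p\in[0,1]^V$. For a state, define $T=w\circ\sigma$ and
\[
H_Q=\diag(\mu)^{-1/2}(T\circ Q)\diag(\mu)^{-1/2}-\diag(p),\qquad X_Q=\theta e^{\beta H_Q}.
\]
Since $|T|\le w$ entrywise, $\|H_Q\|_\op\le2$. We ascend the potential
\[
\Phi=\Sigma(T)-\Lambda\sum_x\mu(x)p(x)-\frac1\beta\sum_Q\tr X_Q .
\]
Its derivative at the current state is the linear functional
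\[
g(\sigma',p')=\sum_{x,y}w(x,y)\sigma'(x,y)\big(1-E(x,y)\big)+\sum_x\mu(x)p'(x)\big(\rho(x)-\Lambda\big),
\]
where
\[
E(x,y)=\sum_Q\frac{Q(x,y)X_Q(x,y)}{\sqrt{\mu(x)\mu(y)}},\qquad\rho(x)=\sum_Q\frac{X_Q(x,x)}{\mu(x)}.
\]
The next lemma is the only place where we use Lemma \ref{lem:cut}.

\begin{lemma}\label{lem:self}
At every state, $g(\sigma,p)\le\xi$.
\end{lemma}
\begin{proof}
By the definitions,
\[
g(\sigma,p)=\Sigma(T)-\Lambda\sum_x\mu(x)p(x)-\sum_Q\tr(X_QH_Q).
\]
Let $\lambda$ be the maximum of $0$ and all eigenvalues of all $H_Q$. Then $T\circ Q\preceq\diag\big(\mu(x)(p(x)+\lambda)\big)$ for all $Q$. So Lemma \ref{lem:cut} gives $\Sigma(T)\le\Lambda\sum_x\mu(x)p(x)+\Lambda\lambda$.

Each of the at most $Nq$ eigenvalues $h$ contributes $\theta he^{\beta h}\ge-\theta/\beta$ to the sum of traces. That sum is therefore at least $\theta\lambda e^{\beta\lambda}-1/\beta$, and
\[
g(\sigma,p)\le\lambda(\Lambda-\theta e^{\beta\lambda})+1/\beta.
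\]
The first term is positive only if $\lambda<\ln(\Lambda/\theta)/\beta$. So the total is at most $(\Lambda\ln(\Lambda/\theta)+1)/\beta=\xi$.
\end{proof}

We cannot afford to compute $X_Q$, but a sketch is enough.

\begin{lemma}\label{lem:sketch}
Suppose $\sum_Q\tr X_Q\le2\beta$, and let $\ell=O(\beta^2\xi^{-2}\log n)$ be large enough. In time $O(q\beta\ell(Z+N))$ one can compute vectors $z_Q(x)\in\R^\ell$ such that
\[
\hat E(x,y)=\sum_QQ(x,y)\langle z_Q(x),z_Q(y)\rangle\quad\text{and}\quad\hat\rho(x)=\sum_Q|z_Q(x)|^2
\]
satisfy $\sum w|E-\hat E|+\sum\mu|\rho-\hat\rho|\le\xi$ w.h.p.
\end{lemma}
\begin{proof}
The matrix $X_Q$ is the Gram matrix of the rows of $\sqrt\theta\,e^{\beta H_Q/2}$. Replace the exponential by its Taylor polynomial of degree $\lceil10\beta\rceil$. As $\|\beta H_Q/2\|_\op\le\beta$, the Taylor error is at most $e^{-12\beta}$, and the new Gram matrix $X'_Q$ is within $\theta e^{-\beta}$ of $X_Q$ in operator norm. Since $\sum w(x,y)/\sqrt{\mu(x)\mu(y)}\le N$, this adds at most $2e^{-\beta}\le\xi/2$ to the error. Also $\sum_Q\tr X_Q'\le3\beta$.

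Multiply the factor by a Johnson--Lindenstrauss matrix with $\kappa=\xi/(12\beta)$, and let $z_Q(x)$ be row $x$ of the result divided by $\sqrt{\mu(x)}$. This takes $O(\beta\ell)$ multiplications of a vector by the sparse matrix $H_Q$. With $a(x)=X'_Q(x,x)/\mu(x)$, the further error due to $Q$ is at most
\[
\kappa\sum_{x,y}w(x,y)\sqrt{a(x)a(y)}+\kappa\sum_x\mu(x)a(x)\le2\kappa\tr X_Q'.
\]
Summing over $Q$ gives at most $6\kappa\beta=\xi/2$.
\end{proof}

\begin{tcolorbox}[breakable]
\textbf{Constructing a Filter}

Start from $\sigma=0$ and $p=0$, and repeat:
\begin{enumerate}
\item Compute $z_Q,\hat E,\hat\rho$ by Lemma \ref{lem:sketch}.
\item If $\sum w|1-\hat E|+\sum\mu\max(\hat\rho-\Lambda,0)\le4\xi$, stop.
\item Let $\sigma'=\operatorname{sign}(1-\hat E)$, and let $p'$ be the indicator of $\hat\rho>\Lambda$. Replace $(\sigma,p)$ by $(1-\alpha)(\sigma,p)+\alpha(\sigma',p')$.
\end{enumerate}
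After stopping, set all $z_Q(x)$ to zero for each $x$ with $\hat\rho(x)>\Lambda+1$. Output
\[
M(x,y)=1-\sum_QQ(x,y)\langle z_Q(x),z_Q(y)\rangle.
\]
\end{tcolorbox}

\begin{proof}[Proof of Lemma \ref{lem:fit}]
Initially $\Phi\ge-1/\beta$, and always $\Phi\le1$. While $\Phi\ge-1/\beta$ we have $\sum_Q\tr X_Q\le\beta+1\le2\beta$, so Lemma \ref{lem:sketch} applies. If the procedure does not stop, then $g(\sigma',p')\ge3\xi$. By Lemma \ref{lem:self}, the first-order change in $\Phi$ is at least $2\alpha\xi$.

Each $H_Q$ changes by a matrix $G_Q$ of operator norm at most $4\alpha\le1/\beta$. By Golden--Thompson and the bound $e^a\le1+a+a^2$ for $|a|\le1$, the new value of $\tr X_Q$ is at most
\[
\tr X_Q+\beta\tr(X_QG_Q)+16\alpha^2\beta^2\tr X_Q.
\]
The second-order loss in $\Phi$ is thus at most $32\alpha^2\beta^2=\alpha\xi$. So $\Phi$ rises by at least $\alpha\xi$ in every round, and there are $O(1/(\alpha\xi))$ rounds.

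At the end, the points whose vectors are set to zero have $\mu$-mass at most $4\xi$. Pairs containing such a point have weight at most $8\xi$, and $M=1$ on them. On the other pairs $M=1-\hat E$. So $\sum w|M|\le12\xi=\eta$. Moreover $M=1$ on close pairs, since all cuts vanish there.

It remains to factor $M$. Let both $u(x)$ and $v(x)$ start with the entry $1$. For each cut $Q$, append
\begin{itemize}
\item $(z_Q(x),0)$ to $u(x)$ and $(0,-z_Q(x))$ to $v(x)$, if $x$ is on the left side;
\item $(0,z_Q(x))$ to $u(x)$ and $(-z_Q(x),0)$ to $v(x)$, if $x$ is on the right side;
\item zeros otherwise.
\end{itemize}
Then $M(x,y)=\langle u(x),v(y)\rangle$, the squared norms are at most $\Lambda+2$, and the dimension is $r=1+2q\ell$.
\end{proof}

\subsection{Listing Close Pairs}
\begin{theorem}\label{thm:list}
Let $n^{1/t}\le m\le n$. Let $A$ and $B$ each consist of at most $m$ points in $[0,L]^D$, where $L=O(1)$ and $D=O(m^{1/t^2})$. Suppose all but at most $m^{4/3}$ pairs of $A\times B$ are far. Then w.h.p.\ all close pairs of $A\times B$ can be listed in time $m^{5/3+O(1/t)}$.
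\end{theorem}

Let $V$ be the disjoint union of $A$ and $B$. Then $\Lambda=O(m^{8/t^2})$. We use Lemma \ref{lem:fit} with $\eta=m^{-2/t}$, so $r=m^{O(1/t)}$. Put $\Gamma=(\Lambda+2)^t=O(m^{8/t})$.

\begin{lemma}\label{lem:product}
In time $m^{5/3+O(1/t)}$, one can w.h.p.\ compute filters $M_1,\dots,M_t$ of dimension $r$ and width $\Lambda+2$ whose entrywise product $P$ satisfies
\[
\sum_{(a,b)\in A\times B}P(a,b)^2\le3\Gamma^2m^{4/3}.
\]
\end{lemma}
\begin{proof}
Sample each pair of $A\times B$ independently with probability $\pi=\min(1,m^{-1/3}r\log^2n)$, and let $\mathcal S$ be the set of sampled far pairs. For $j=1,\dots,t$, obtain $M_j$ from Lemma \ref{lem:fit} with weights proportional to $|M_1\circ\dots\circ M_{j-1}|$ on $\mathcal S$ and its transpose. If these weights all vanish, take $M_j\equiv1$. Each step multiplies the sum of absolute values over $\mathcal S$ by at most $\eta$, so
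\[
\sum_{\mathcal S}|P|\le\eta^tm^2=1.
\]
W.h.p.\ $|\mathcal S|\le m^{5/3+O(1/t)}$, which gives the time bound.

We pass from the sample to all pairs by a union bound. Round the coordinates of all factor vectors toward zero, to multiples of $m^{-O(1)}$. This turns $P$ into a matrix $P'$ with $|P'|\le\Gamma$ and $|P-P'|\le m^{-2}$ entrywise. The matrix $P'$ belongs to a family of size $\exp(O(mr\log m))$ that does not depend on the sample.

Consider a member of the family whose absolute values sum to at least $\Gamma m^{4/3}$ over the far pairs of $A\times B$. Its sum over $\mathcal S$ is at least $\pi\Gamma m^{4/3}/2>2$. This is certain if $\pi=1$. Otherwise, by the Chernoff bound, it fails with probability at most $\exp(-mr\log^2n/8)$. So w.h.p.\ it holds for all such members at once.

Our $P'$ has $\sum_{\mathcal S}|P'|\le2$, so it is not such a member. Hence $|P|$ sums to at most $\Gamma m^{4/3}+1$ over the far pairs. The other pairs add at most $\Gamma m^{4/3}$. Multiplying by $\max|P|\le\Gamma$ gives the claim.
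\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:list}]
Compute $P$ by Lemma \ref{lem:product}. It equals $1$ on every close pair. Write $M_j(a,b)=\langle u_j(a),v_j(b)\rangle$.

\emph{Heavy rows and columns.} The \emph{mass} of a row or column is the sum of $P^2$ over it. Let $\Theta_0=\Gamma^2m^{2/3}$. Estimate all masses by sampling entries at rate $O(m^{-2/3}\log n)$, and mark the rows and columns whose estimate exceeds $2\Theta_0$. Since $P^2\le\Gamma^2$, w.h.p.\ everything of mass above $4\Theta_0$ is marked and nothing of mass below $\Theta_0$ is. So at most $6m^{2/3}$ rows and columns are marked. Check all their pairs directly in time $O(m^{5/3}D)$, and delete them.

\emph{Short vectors.} Set
\[
K=200\lceil\log_2m\rceil,\qquad h=\lceil K\Theta_0\rceil,\qquad R=\lceil4\cdot3^tK\Theta_0\rceil.
\]
Draw independent uniform vectors $\zeta_{ij}\in\{\pm1\}^r$ for $i\le R$ and $j\le t$. Define $\hat u(a),\hat v(b)\in\R^R$ by
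\[
\hat u(a)_i=R^{-1/2}\prod_j\langle\zeta_{ij},u_j(a)\rangle,\qquad\hat v(b)_i=R^{-1/2}\prod_j\langle\zeta_{ij},v_j(b)\rangle.
\]
We have $\mathbb E\langle\zeta,u\rangle\langle\zeta,v\rangle=\langle u,v\rangle$ and $\mathbb E\langle\zeta,u\rangle^2\langle\zeta,v\rangle^2\le3|u|^2|v|^2$. So $\langle\hat u(a),\hat v(b)\rangle$ has mean $P(a,b)$ and variance at most $3^t\Gamma^2/R$.

\emph{Buckets.} Independently, give each point of $A$ and each point of $B$ a uniform bucket in $[h]$ and a uniform sign $\chi$. For a rectangle $A'\times B'$, form the vector $\sum\chi(a)\hat u(a)$ over the points of $A'$ in each bucket, and likewise for $B'$. One product of an $h\times R$ matrix and an $R\times h$ matrix gives the inner products for all $h^2$ pairs of buckets.

Fix a surviving close pair $(a,b)$, and let $J$ be the inner product for its pair of buckets. The products $\chi(a')\chi(b')$ are orthonormal over distinct pairs $(a',b')$. Another pair falls in the same two buckets with probability $1/h$ if it shares a point with $(a,b)$, and $1/h^2$ otherwise. Therefore
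\[
\mathbb E\Big(J-\chi(a)\chi(b)\,\mathbf 1[(a,b)\in A'\times B']\Big)^2\le\frac{8\Theta_0}{h}+\frac{3\Gamma^2m^{4/3}}{h^2}+\Big(1+\frac mh\Big)^2\frac{3^t\Gamma^2}{R}\le\frac{12}K.
\]
So, except with probability $48/K$, the test $|J|>1/2$ correctly decides whether $(a,b)\in A'\times B'$.

Number the points of $A$ and of $B$ in binary. Use $2\lceil\log_2m\rceil$ rectangles, each consisting of the pairs in which one given bit of the two numbers is $1$. For each pair of buckets, read off a candidate pair from the tests and check its distance. The pair $(a,b)$ is found with probability at least $1/2$. After $O(\log n)$ independent repetitions, w.h.p.\ all close pairs are found.

Computing and summing the vectors takes $mR\cdot m^{O(1/t)}=m^{5/3+O(1/t)}$ time. The matrix products take $m^{1.6+O(1/t)}$ time, and the checks take $m^{4/3+O(1/t)}$ time.
\end{proof}

\section{Spanner Construction}
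We now return to arbitrary dimension $d$, still at distance scale $1$. Define the constants
\[
\gamma=\frac1{3t^2},\qquad J=3t^4,\qquad\delta_J=0,\qquad\delta_{j-1}=c_0(\delta_j+1)\quad(j=J,\dots,1),
\]
and put $s=\delta_0$, $L=4s+1$ and $C=2L/\gamma$. Note that $C=t^{O(t^4)}$.

\subsection{Reducing the Dimension}
We first show that one Lipschitz function separates many pairs of any set that has no dense ball.

\begin{lemma}\label{lem:one}
Let $Y\subset\R^d$ have at most $m$ points. Suppose each ball of radius $C$ around a point of $Y$ contains fewer than $|Y|/4$ points of $Y$. In time $O(|Y|d)$ one can find a $1$-Lipschitz function $f:\ell_\infty^d\to[0,L]$, computable in time $O(d)$, that equals $0$ on at least $|Y|/4$ points of $Y$ and equals $L$ on at least $m^{-\gamma}|Y|/4$ of them.
\end{lemma}
\begin{proof}
Let $z$ be the coordinatewise median of $Y$. The points within $C/2=L/\gamma$ of $z$ are pairwise within $C$, so there are fewer than $|Y|/4$ of them.

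Start with $W=Y$, and go through the $2d$ functions $\phi(x)=\pm(x_i-z_i)$. For the current $\phi$, let
\[
W_j=\{x\in W:\phi(x)>jL\},\qquad j=0,\dots,1/\gamma.
\]
If $W_{1/\gamma}$ is empty, move on. Otherwise some $j<1/\gamma$ has $|W_j|\le m^\gamma|W_{j+1}|$. Record $(\phi,j)$, mark the points of $W_{j+1}$, and remove $W_j$ from $W$. Stop once at least $|Y|/4$ points have been removed in total.

This must happen. Otherwise more than $3|Y|/4$ points would remain at the end, all within $L/\gamma$ of $z$. Each step removes at most $|Y|/2$ points because $z$ is a median, so at least $|Y|/4$ points remain when we stop. At least $m^{-\gamma}|Y|/4$ points are marked.

Let $f(x)$ be the maximum of $\phi(x)-jL$ over the recorded pairs, truncated to $[0,L]$. It is $0$ on the remaining points and $L$ on the marked ones.
\end{proof}

\begin{lemma}\label{lem:reduce}
Let $X\subset\R^d$ have at most $m$ points. Suppose each ball of radius $C$ around a point of $X$ contains fewer than $m^{1-\gamma}/4$ points of $X$. In time $m^{1+O(\gamma)}d$ one can compute a $1$-Lipschitz map $F:X\to[0,L]^D$, with $D=O(m^{1/t^2})$, such that w.h.p.\ every $x\in X$ has fewer than $m^{1-\gamma}$ points $y\in X$ with $\|F(x)-F(y)\|_\infty\le s$.
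\end{lemma}
\begin{proof}
Start with $F\equiv0$, and measure distances through $F$. In each round, sample $O(m^\gamma\log n)$ points. If none of them has at least $m^{1-\gamma}$ points within distance $2s$, stop. Otherwise let $Y$ be such a ball. Apply Lemma \ref{lem:one} to $Y$ in the original coordinates, and append $f$ to $F$ as a new coordinate.

Before the round, all pairs in $Y$ were within $4s$. After it, at least $m^{-\gamma}|Y|^2/16\ge m^{2-3\gamma}/16$ of them are at distance $L>4s$. Distances never decrease, so at most $16m^{3\gamma}=16m^{1/t^2}$ coordinates are appended. Each round takes $O(md+m^{1+\gamma}D\log n)$ time.

If some ball of radius $s$ has at least $m^{1-\gamma}$ points, then w.h.p.\ the sample hits it, and the procedure does not stop.
\end{proof}

\subsection{Covering the Image}
\begin{lemma}\label{lem:cover}
Let $X$ have at most $m$ points, where $n^{1/t}\le m\le n$, and let $F:X\to[0,L]^D$ with $D=O(m^{1/t^2})$. Measure distances through $F$. In time $m^{5/3+O(1/t)}$ one can w.h.p.\ compute subsets of $X$ such that
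\begin{itemize}
\item Each subset lies within distance $s$ of a point of $X$;
\item Each pair at distance at most $1$ lies in a common subset; and
\item The sizes of the subsets sum to $O(m^{1+1/J}\log n)$.
\end{itemize}
\end{lemma}
\begin{proof}
For $j=1,\dots,J$, let $S_j$ contain each point independently with probability $m^{j/J-1}$. Thus $S_J=X$. Start from $X_1=X$. At level $j$, list all pairs $(x,z)\in X_j\times S_j$ within distance $\delta_j+1$. For each $z\in S_j$, output the set of points listed with $z$. Let $X_{j+1}$ consist of the points of $X_j$ that have no point of $S_j$ within $\delta_j$.

We bound the number of pairs of $X_j\times S_j$ within distance $c_0(\delta_j+1)=\delta_{j-1}$. If $x\in X_j$ and $j\ge2$, then $\Ball(x,\delta_{j-1})$ misses $S_{j-1}$. W.h.p.\ every ball with this property has $O(m^{1-(j-1)/J}\log n)$ points. The same bound is trivial for $j=1$. So w.h.p.\ the ball contains $O(m^{1/J}\log n)$ points of $S_j$. The number of pairs is therefore $O(m^{1+1/J}\log n)\le m^{4/3}$. This proves the size bound. It also lets us do the listing by Theorem \ref{thm:list}, after dividing all coordinates by $\delta_j+1$.

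The first property holds since $\delta_j+1\le s$. For the second, note that $X_{J+1}=\emptyset$. Given $x,y$ within distance $1$, take the largest $j$ for which both are in $X_j$. One of them has a point $z\in S_j$ within $\delta_j$, and so both are listed with $z$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
The following procedure handles one distance scale. The symbol $n$ always denotes the size of the original input.

\begin{tcolorbox}[breakable]
\textbf{Procedure} $\textsf{Build}(X)$, with $m=|X|$:
\begin{enumerate}
\item If $m\le n^{1/t}$, add an edge between every two points of $X$ and return.
\item Sample $O(m^\gamma\log n)$ \emph{landmarks} from $X$, and join each of them to all other points of $X$. Let $X'$ be the set of points at distance more than $C$ from every landmark.
\item Compute a map $F$ on $X'$ by Lemma \ref{lem:reduce}.
\item Cover $X'$ by Lemma \ref{lem:cover}, and call $\textsf{Build}$ on each subset in the original coordinates.
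\end{enumerate}
\end{tcolorbox}

W.h.p.\ the landmarks hit every ball of radius $C$ that is centered in $X$ and has at least $m^{1-\gamma}/4$ points. So $X'$ meets the hypothesis of Lemma \ref{lem:reduce}. By Lemmas \ref{lem:reduce} and \ref{lem:cover}, every recursive call is on fewer than $m^{1-\gamma}$ points. There are polynomially many calls, so w.h.p.\ all of them succeed.

\begin{lemma}\label{lem:time}
W.h.p., $\textsf{Build}$ adds $n^{1+O(1/t)}$ edges and takes time $n^{O(1/t)}(nd+n^{5/3})$.
\end{lemma}
\begin{proof}
Since $(1-\gamma)^{3t^3}\le1/t$, the recursion has depth at most $3t^3$. From one level to the next, the total size of the sets grows by a factor $O(n^{1/J}\log n)$. As $3t^3/J=1/t$, the total size over all calls is $n^{1+1/t+o(1)}$.

A call on $m$ points adds at most $m\,n^{O(1/t)}$ edges. Apart from its recursive calls, it takes time $n^{O(1/t)}(md+m^{5/3})\le m\,n^{O(1/t)}(d+n^{2/3})$. This includes computing the lengths of its edges. Summing over the calls gives both bounds.
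\end{proof}

\begin{lemma}\label{lem:stretch}
W.h.p., any two points of $X$ at distance at most $1$ are joined by a path with at most two edges and length at most $2C+1$.
\end{lemma}
\begin{proof}
We use induction on the recursion. The claim is clear in Step 1. If one of the two points is within $C$ of a landmark, the path through that landmark has length at most $2C+1$. Otherwise both points lie in $X'$. Their images under $F$ are within distance $1$, so some recursive call contains both.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Run $\textsf{Build}$ at each scale $2^i$, for $0\le i\le\lceil\log_2\Delta\rceil$, and take the union of the edges. Abort any run that exceeds the bounds of Lemma \ref{lem:time}. A pair with distance in $(2^{i-1},2^i]$ gets stretch at most $4C+2$ from scale $2^i$. At most $n^2$ scales are needed in this way, so w.h.p.\ all of them succeed. Taking $t$ to be a large enough multiple of $1/\eps$ gives the stated size and time, and stretch $4C+2=t^{O(t^4)}$.
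\end{proof}

\subsection{Proof of Theorem \ref{thm:apps}}
Build the spanner with parameter $\eps/2$, and let $c$ be its stretch.

For nearest neighbors, let each vertex $z$ record the nearest point of $B$ among itself and its neighbors. Each $a\in A$ then finds its shortest path of at most two edges to $B$ by scanning its own record and those of its neighbors. The endpoint of this path is a $c$-approximate nearest neighbor. The total time is linear in the size of the spanner.

A minimum spanning tree of the spanner is $c$-approximate, because each edge of an optimal tree can be replaced by its path.

For the embedding, we use Matou\v{s}ek's theorem \cite{Mat}. For any $n$-point metric and integer $j\ge2$, the distances to $O(jn^{1/j}\log n)$ suitably sampled random subsets give, w.h.p., an embedding into $\ell_\infty$ with distortion $2j-1$. The sampling does not depend on the metric. Apply this to the shortest path metric of the spanner, with $j=\lceil4/\eps\rceil$. Each coordinate takes one run of Dijkstra's algorithm. The total time is $O(n^{1+\eps}\log\Delta)$, and the distortion is $(2j-1)c$. \qed

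\begin{thebibliography}{99}\small
\bibitem{Ach} D. Achlioptas. Database-friendly random projections. \emph{JCSS}, 2003.
\bibitem{ADDJS} I. Alth\"ofer, G. Das, D. Dobkin, D. Joseph, J. Soares. On sparse spanners of weighted graphs. \emph{Discrete Comput. Geom.}, 1993.
\bibitem{ACP} A. Andoni, D. Croitoru, M. P\u{a}tra\c{s}cu. Hardness of nearest neighbor under L-infinity. \emph{FOCS}, 2008.
\bibitem{APSZ} A. Andoni, M. Paez, K. Singal, T. Zhang. Fast geometric spanners via approximate nearest neighbor search. arXiv:2609.26934.
\bibitem{AK} S. Arora, S. Kale. A combinatorial, primal-dual approach to semidefinite programs. \emph{JACM}, 2016.
\bibitem{AP} B. Awerbuch, D. Peleg. Sparse partitions. \emph{FOCS}, 1990.
\bibitem{Bha} R. Bhatia. \emph{Matrix Analysis}. Springer, 1997.
\bibitem{CKR} G. Calinescu, H. Karloff, Y. Rabani. Approximation algorithms for the 0-extension problem. \emph{SODA}, 2001.
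\bibitem{CW} D. Coppersmith, S. Winograd. Matrix multiplication via arithmetic progressions. \emph{J. Symbolic Comput.}, 1990.
\bibitem{DKL} R. David, Karthik C. S., B. Laekhanukit. On the complexity of closest pair via polar-pair of point-sets. arXiv:1608.03245.
\bibitem{GS} O. Gold, M. Sharir. Dominance product and high-dimensional closest pair under $L_\infty$. \emph{ISAAC}, 2017.
\bibitem{HIS} S. Har-Peled, P. Indyk, A. Sidiropoulos. Euclidean spanners in high dimensions. \emph{SODA}, 2013.
\bibitem{Ind} P. Indyk. On approximate nearest neighbors under $\ell_\infty$ norm. \emph{JCSS}, 2001.
\bibitem{ILLP} P. Indyk, M. Lewenstein, O. Lipsky, E. Porat. Closest pair problems in very high dimensions. \emph{ICALP}, 2004.
\bibitem{KK} P. Kar, H. Karnick. Random feature maps for dot product kernels. \emph{AISTATS}, 2012.
\bibitem{KKK} M. Karppa, P. Kaski, J. Kohonen. A faster subquadratic algorithm for finding outlier correlations. \emph{SODA}, 2016.
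\bibitem{KPP} R. Krauthgamer, A. Petruschka, N. Petruschka. Fast metric decompositions in high dimension. arXiv:2608.22488.
\bibitem{LMRSS} T. Lee, R. Mittal, B. Reichardt, R. \v{S}palek, M. Szegedy. Quantum query complexity of state conversion. \emph{FOCS}, 2011.
\bibitem{Mat} J. Matou\v{s}ek. On the distortion required for embedding finite metric spaces into normed spaces. \emph{Israel J. Math.}, 1996.
\bibitem{Pagh} R. Pagh. Compressed matrix multiplication. \emph{ACM Trans. Comput. Theory}, 2013.
\bibitem{SS} N. Srebro, A. Shraibman. Rank, trace-norm and max-norm. \emph{COLT}, 2005.
\bibitem{TZ} M. Thorup, U. Zwick. Approximate distance oracles. \emph{JACM}, 2005.
\bibitem{Val} G. Valiant. Finding correlations in subquadratic time, with applications to learning parities and the closest pair problem. \emph{JACM}, 2015.
\bibitem{WZ} N. White, T. Zhang. Approximate nearest neighbor in ultra-high dimensional $\ell_\infty$. arXiv:2609.09427.
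\end{thebibliography}
\end{document}
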